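# Exact Minimax Regret for Empirical Bayes Estimation in the Discrete Linear Exponential Family

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the minimax regret of nonparametric empirical Bayes estimation, with its leading constant, in the Poisson, Binomial and negative Binomial models when the prior has a bounded exponential moment of order $\epsilon$. Under scaled squared error loss, the Poisson regret is asymptotic to $(1+\epsilon)^{-2}(\log n)^2\log\log n/n$, and the Binomial regret to an explicit multiple of $(\log n)^2/n$. Under regular squared error loss, the Poisson regret is asymptotic to $\Gamma_\epsilon(\log n)^3/n$, where $\Gamma_\epsilon$ is the value of a planar equilibrium problem. For geometric and negative Binomial counts we solve the corresponding extremal problem. There the regret is asymptotic to $4\pi^{-2}\log n/n$ under both losses, with no condition on the prior.

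## 1. Introduction

An empirical Bayes rule learns a shrinkage function from the same data to which it is applied. The cost of this learning is the regret, the excess risk over the Bayes rule. This article computes that cost for count data from the discrete linear exponential (DLE) model
$$
Y_i\mid\theta_i\overset{ind.}{\sim}p(y\mid\theta_i)=\frac{a_y\theta_i^y}{g(\theta_i)},\qquad \theta_i\overset{i.i.d.}{\sim}G .
$$
Writing $b_y=a_y/a_{y+1}$, we consider three members of the family.

| Model | $a_y$ | $g(\theta)$ | $b_y$ |
|---|---|---|---|
| Poisson | $1/y!$ | $e^\theta$ | $y+1$ |
| Binomial, $m\ge2$ trials, odds $\theta$ | $\binom my$ | $(1+\theta)^m$ | $\frac{y+1}{m-y}$ |
| Negative Binomial (NB), real $r\ge1$, $\theta<1$ | $\binom{y+r-1}{y}$ | $(1-\theta)^{-r}$ | $\frac{y+1}{y+r}$ |

The losses are $\ell^{(k)}(\theta,\delta)=\theta^{-k}(\theta-\delta)^2$, called regular for $k=0$ and scaled for $k=1$ (Clevenson and Zidek, 1975). For fixed $\epsilon>0$ and $B>1$, the prior lies in
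$$
\mathcal G=\Big\{G:\int e^{\epsilon\theta}\,dG(\theta)\le B\Big\}.
$$

Under an exponential moment condition of this kind, Banerjee, Liu, Mukherjee and Sun (2019, Theorems 3A and 3B) bound the excess loss of a kernel Stein estimator in the Poisson and Binomial models. Their rates are $n^{-1/2}\log^4n$ for $k=1$ and $n^{-1/2}\log^3n$ for $k=0$.

More is known for the Poisson model with $k=0$. Building on Brown, Greenshtein and Ritov (2013), Polyanskiy and Wu (2021) proved that the minimax regret over subexponential priors has order $\log^3n/n$, and that the rule of Robbins (1956) attains this order. So do minimum-distance estimators (Jana, Polyanskiy and Wu, 2022) and empirical risk minimizers (Jana et al., 2023). A recent preprint (arXiv:2612.48985) obtains the same order for deterministic means, and Shen and Wu (2022) treat heavier tails.

These optimality results leave the constant undetermined, and they concern one model and one loss. We obtain the exact first-order asymptotics in all three models and for both losses. The one exception is the Binomial model with $k=0$, where we show that the regret does not tend to zero. The main step identifies the covariance of an efficient estimator of the marginal pmf with a difference of two Bergman kernels, whose limit comes from logarithmic potential theory.

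Section 2 sets up the estimation problem and Section 3 states the results. Proofs are in the Appendix. Throughout, $L=\log n$, and $c,C$ are positive constants that do not depend on $n$ or $G$.

## 2. Regret and Estimation in the DLE Family

### 2.1 Robbins' formula and the regret

Let $p_y$ be the marginal pmf and $t_y=\mathbb E(\theta\mid Y=y)$. The sequence $t_y$ is nondecreasing, and $t_y=b_yp_{y+1}/p_y$ whenever $a_{y+1}>0$.

For $k=1$ we follow Banerjee et al. (2019) and require every rule, including the Bayes rule, to return $0$ when $Y_i=0$. We allow $\theta=0$ and put $\ell^{(1)}(0,0)=0$. This is only a convenience: by Fatou's lemma, the atom at $0$ in our lower bounds can be moved to a small positive value.

Let $\mathcal L_n^{(k)}(\boldsymbol\theta,\boldsymbol\delta)=n^{-1}\sum_i\ell^{(k)}(\theta_i,\delta_i)$ and let $\boldsymbol\delta^\pi$ be the Bayes rule. The minimax regret is
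$$
\mathcal R_n^{(k)}=\inf_{\boldsymbol\delta}\sup_{G\in\mathcal G}\mathbb E\big\{\mathcal L_n^{(k)}(\boldsymbol\theta,\boldsymbol\delta)-\mathcal L_n^{(k)}(\boldsymbol\theta,\boldsymbol\delta^\pi)\big\}.
$$
For $k=0$, the following reduction appears in Polyanskiy and Wu (2021).

**Lemma 1.** *The Bayes rule is $\delta_i^\pi=t_{Y_i-k}$ for $Y_i\ge k$, and*
$$
\mathcal R_{n+1}^{(k)}=\inf_{\hat t}\sup_{G\in\mathcal G}\mathbb E\sum_{y:\,a_{y+k}>0}p_yb_y^{-k}(\hat t_y-t_y)^2,
$$
*where $\hat t$ is based on $n$ observations. The rule corresponding to $\hat t$ is $\delta_i=\hat t_{Y_i-k}$, with $\hat t$ computed without $Y_i$.*

### 2.2 Shrinkage by quadratic optimization

We convert an estimate of the pmf into an estimate of $t_y$ by a cellwise version of the criterion of Jana et al. (2023).

**Definition 1.** For a real sequence $\hat p$ and $T>0$, let $\mathsf{Rob}_y(\hat p,T)$ be a minimizer of $\hat p_yt^2-2b_y\hat p_{y+1}t$ over $t\in[0,T]$.

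**Lemma 2.** *Let $\hat t_y=\mathsf{Rob}_y(\hat p,T)$ and $e=\hat p-p$. If $t_y\le T$, then*
$$
p_y|\hat t_y-t_y|\le|b_ye_{y+1}-\hat t_ye_y|\le|b_ye_{y+1}-t_ye_y|+|e_y|\,|\hat t_y-t_y|. \tag{1}
$$
*If moreover $\hat p$ is the empirical pmf of $n$ observations, then*
$$
np_y\,\mathbb E(\hat t_y-t_y)^2\le(\sqrt{b_yT}+T)^2. \tag{2}
$$

**Definition 2 (estimator for the scaled loss).** Put $\eta=1/\log L$ and $X_\epsilon=2/\log(1+\epsilon/2)$. Let $\hat t_y=\mathsf{Rob}_y(\hat p,T_y)$, where $\hat p$ is the empirical pmf and $T_y$ is chosen as follows.

- In the Poisson model, $T_y=\{L+\log L+y\log(1/\eta)\}/(1+\epsilon-\eta)$ for $y<\lfloor X_\epsilon L\rfloor$. For the remaining $y$ we set $\hat t_y=0$.
- In the Binomial model, $T_0=\epsilon^{-1}\log B$ and $T_y=(L+\log L)/\epsilon$ for $y\ge1$.

In the other cases we first smooth the empirical pmf by weighted least squares on a subspace. These estimators are constructed in Section A.5.

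## 3. Theory

### 3.1 An equilibrium problem

This subsection concerns the Poisson and NB models. Put $s=L$ and $U_*(u)=(1+\epsilon)u$ in the first, and $s=1$ and $U_*=0$ in the second. Fix $X>0$ and $I=[0,\Theta]$, with $\Theta\le1$ in the NB model, and let $N=\lfloor XL\rfloor$.

A *profile* is a continuous nondecreasing function $U\ge U_*$ on $I$ that is convex in $\log u$. Its *slope* is its derivative in $\log u$. A profile describes priors with mass about $g(su)n^{-U(u)}$ near $\theta=su$.

**Definition 3.** Given a profile $U$, define $Q_0$ and $u(\cdot)$ on a set $\Sigma\subset\mathbb C$ as follows.

- Poisson: $\Sigma=\mathbb C$ and $Q_0(z)=\frac12\inf_{0<u\le\Theta}\{U(u)+|z|^2/u\}$. For $z\ne0$ the minimizer is unique, and we call it $u(z)$.
- NB: $\Sigma=\{|z|^2\le\Theta\}$, $Q_0(z)=\frac12U(|z|^2)$ and $u(z)=|z|^2$.

Let $Q_1=\min(Q_0,U-\frac12)$ on $I$ and $Q_1=Q_0$ elsewhere. For $i=0,1$, let $\sigma_i$ be the measure of mass $X$ on $\Sigma$ that minimizes
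$$
\mathcal E_i(\sigma)=\iint\log\frac1{|z-z'|}\,d\sigma\,d\sigma+2\int Q_i\,d\sigma .
$$
Let $\mu$ be the restriction of $\sigma_0-\sigma_1$ to $\Sigma\setminus I$, and put
$$
\Gamma(U)=\int F\,d\mu,\qquad F(z)=|z-u(z)|^2 .
$$

To connect $\Gamma$ with estimation, let $\mathbf v(u)=(a_y(su)^y)_{y=0}^N$. For a profile $U_n$, let $V$ be the matrix with columns $n^{-U_n(u_j)}\mathbf v(u_j)$, where $u_0,\dots,u_N\in I$ maximize $|\det V|$. These nodes are weighted Fekete points. By Cramer's rule, for each $u\in I$,
$$
n^{-U_n(u)}\mathbf v(u)=V\mathbf c\quad\text{for some }\mathbf c\text{ with }\|\mathbf c\|_\infty\le1. \tag{3}
$$
Let $H$ be a measure on $I$ such that
$$
H\ge H_0:=L^{-2}\sum_jn^{-U_n(u_j)}\delta_{u_j},\qquad\int n^{U_n}\,dH=O(L), \tag{4}
$$
and put $q=\int\mathbf v\,dH$. From $V$ and $q$ define
$$
\begin{gathered}
W=\sqrt n\,\operatorname{diag}(q)^{-1/2}V,\qquad S=WW^T,\qquad D_\lambda=\lambda S(\mathrm{Id}+\lambda S)^{-1},\\
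\bar t_y=b_yq_{y+1}/q_y,\qquad (A\zeta)_y=\sqrt{b_y\bar t_y}\,\zeta_{y+1}-\bar t_y\zeta_y\quad(0\le y<N).
\end{gathered} \tag{5}
$$
The matrix $A$ linearizes Robbins' formula, and $\|A\|=O(s)$. The matrix $D_\lambda$ selects the directions in which the pmf can vary by more than the sampling noise.

**Proposition 1.** *Let $U_n$ be uniformly bounded profiles that converge to a profile $U$ locally uniformly on $(0,\Theta]$, and let (4) hold. If $\lambda$ is any fixed real power of $L$, then*
$$
\frac{\operatorname{tr}D_\lambda}{L}\to\mu(\mathbb C),\qquad\frac{\operatorname{tr}(AD_\lambda A^T)}{s^2L}\to\Gamma(U).
$$

**Proposition 2.** *In the NB model the following hold.*

*(a) If $\Theta=1$, $X$ is large and $U$ has slope at most $X$, then $\Gamma(U)\le4/\pi^2+C/\log X$ for an absolute constant $C$.*

*(b) If $U=0$ and $X=3/\log(1/\Theta)$, then $\liminf_{\Theta\uparrow1}\Gamma(U)\ge4/\pi^2$.*

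### 3.2 The exact minimax regret

**Theorem 1A (scaled loss).** *As $n\to\infty$,*
$$
n\mathcal R_n^{(1)}\sim
\begin{cases}
\dfrac{(\log n)^2\log\log n}{(1+\epsilon)^2}&\text{in the Poisson model},\\[2ex]
\dfrac{(\log n)^2}{\epsilon^2}\displaystyle\sum_{y=1}^{m-1}\frac{m-y}{y+1}&\text{in the Binomial model},\\[2ex]
\dfrac4{\pi^2}\log n&\text{in the NB model}.
\end{cases}
$$
*In the first two cases the estimator of Definition 2 attains this value.*

Let $\Gamma_\epsilon$ be the supremum of $\Gamma(U)$ over Poisson profiles, with $\Theta=3/\epsilon$ and $X=X_\epsilon$.

**Theorem 1B (regular loss).** *We have $0<\Gamma_\epsilon<\infty$ and, as $n\to\infty$,*
$$
n\mathcal R_n^{(0)}\sim
\begin{cases}
\Gamma_\epsilon(\log n)^3&\text{in the Poisson model},\\[1ex]
\dfrac4{\pi^2}\log n&\text{in the NB model}.
\end{cases}
$$
*In the Binomial model, $\inf_n\mathcal R_n^{(0)}>0$. The NB statements of both theorems also hold with $\mathcal G$ replaced by the class of all priors on $[0,1)$.*

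**Remark 1.** Banerjee et al. (2019) bound the realized excess loss in probability. Fix $G\in\mathcal G$, with $\mathbb E\theta^{-1}<\infty$ if $k=1$. In the five cases with vanishing regret, the realized excess loss of our rules is $O_p(\mathcal R_n^{(k)})$.

To see this, put $\Delta_i=\delta_i-\delta^\pi_i$. The excess loss is $n^{-1}\sum\theta_i^{-k}\Delta_i^2$, whose mean is the regret, plus a cross term. Given the data, the cross term is centered and has variance at most $4Mn^{-2}\sum\Delta_i^2\,\mathbb E(\theta_i^{-k}\mid Y_i)$. Here $M=\max_i\mathbb E(\theta_i^2\mid Y_i)$ for $k=0$, and $M=\mathbb E(\theta^{-1}\mid Y=0)\max_it_{Y_i}^2$ for $k=1$. The moment condition gives $M=O_p(L^2)$, and $M=O(1)$ in the NB model. Thus $M/n=O_p(\mathcal R_n^{(k)})$, which proves the claim.

**Remark 2.** In the Binomial model $t_m$ is not identifiable. The Binomial case of Theorem 3B of Banerjee et al. (2019) must therefore exclude the cell $y=m$.

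**Remark 3.** We do not have a closed form for $\Gamma_\epsilon$. Our Poisson and Binomial estimators use the constants that define $\mathcal G$, whereas the NB estimator uses no information about the prior.

## Appendix A. Technical Details and Proofs

We first state three auxiliary lemmas, which are proved in Section A.5. As in Polyanskiy and Wu (2021), the lower bound perturbs a base prior in many directions. We use the van Trees inequality in place of Assouad's lemma in order to retain the constant.

**Lemma A.** *Let $N=O(L)$, with $N=m$ in the Binomial model. Let $\theta_0,\dots,\theta_N$ be distinct, and let $\gamma_j>0$ satisfy $\sum\gamma_je^{\epsilon\theta_j}\to0$. Put $q_y=\sum_j\gamma_jp(y\mid\theta_j)$ and $V_{yj}=L^2\gamma_jp(y\mid\theta_j)$, and suppose that $n\sum_{y>N}q_y\le1$. Then, with the notation (5) and $\lambda=L^{-7}$,*
$$
n\mathcal R_{n+1}^{(k)}\ge(1-o(1))\sum_{y=1}^{N-1}b_y^{-k}\big\{(AD_\lambda A^T)_{yy}-CL^{-1}(AA^T)_{yy}\big\}_+ .
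$$

**Lemma B.** *In the Poisson model, consider the priors in $\mathcal G$ supported on $[0,\Theta L]$, and let $\Gamma^*$ be the supremum of $\Gamma$ over all profiles. In the NB model, take $\Theta=1$, consider all priors, and let $\Gamma^*$ be the supremum over profiles of slope at most $X$. There is an estimator with $0\le\hat t_y\le Cs$ such that, uniformly over these priors,*
$$
n\,\mathbb E\sum_{y<N}p_y(\hat t_y-t_y)^2\le(\Gamma^*+o(1))s^2L .
$$

**Lemma C.** *In the NB model, for each $X\ge4$ there is an estimator such that, for large $n$ and all priors,*
$$
n\,\mathbb E\sum_{y\ge N}p_y(\hat t_y-t_y)^2\le C_rL/X,
$$
*where $C_r$ depends only on $r$.*

We use two facts from potential theory (Saff and Totik, 1997, Theorems I.1.3 and II.3.2). They apply because $Q_i$ is lower semicontinuous and grows quadratically when $\Sigma=\mathbb C$. By a *potential* we mean a function $\int\log|z-z'|\,d\sigma(z')+\text{const}$, where $\sigma$ has compact support and mass $X$. The abbreviation q.e. means outside a set of zero capacity.

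- The minimizer $\sigma_i$ exists, is unique, and has compact support and finite energy. It has a potential $\phi_i$ with $\phi_i\le Q_i$ q.e. on $\Sigma$ and $\phi_i\ge Q_i$ on the support of $\sigma_i$.
- (Domination.) Let $\phi$ be a potential of a measure $\sigma$ of finite energy. A potential that is at most $\phi$ $\sigma$-almost everywhere is at most $\phi$ everywhere. In particular, every potential $v$ with $v\le Q_i$ q.e. on $\Sigma$ satisfies $v\le\phi_i$.

It follows that $\psi:=\phi_0-\phi_1\ge0$.

### A.1 Proofs of Lemmas 1 and 2

Let $M_y=\int\theta^y/g(\theta)\,dG$. Then
$$
\mathbb E[\ell^{(k)}(\theta,\delta);\,Y=y+k]=a_{y+k}(M_{y+2}-2\delta M_{y+1}+\delta^2M_y).
$$
This is minimized at $\delta=t_y$ and exceeds its minimum by $p_yb_y^{-k}(\delta-t_y)^2$. Conditioning on the other $n$ observations, each coordinate of a rule therefore has the regret displayed in Lemma 1 for some estimator $\hat t^{(i)}$. By convexity, the average of these estimators does at least as well as the rule. The leave-one-out construction gives the reverse inequality.

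For Lemma 2, optimality gives $(\hat p_y\hat t_y-b_y\hat p_{y+1})(\hat t_y-t_y)\le0$. Since $p_yt_y=b_yp_{y+1}$, this reads
$$
p_y(\hat t_y-t_y)^2\le(b_ye_{y+1}-\hat t_ye_y)(\hat t_y-t_y),
$$
which proves (1). Inequality (2) follows from Minkowski's inequality and $\mathbb Ee_y^2\le p_y/n$. ∎

### A.2 Proof of Proposition 1

*Step 1: a polynomial representation.* Let $\xi$ be exponential with rate $L$ in the Poisson model, and $\mathrm{Beta}(1,r-1)$ in the NB model, with $\xi=1$ if $r=1$. Then $\mathbb E\xi^y=1/(a_ys^y)$. Let $\nu_0$ be the image of $H(du)\times\mathrm{Law}(\xi)\times d\omega/2\pi$ under $z=\sqrt{\xi u}\,e^{i\omega}$.

Put $w_y=q_y/(a_ys^y)^2$. The monomials $\pi_y=z^y/\sqrt{w_y}$ are orthonormal in $L^2(\nu_0)$. Define
$$
P_f=\sum_{y\le N}f_y\pi_y,\qquad\nu_1=\nu_0+\lambda n\sum_jn^{-2U_n(u_j)}\delta_{u_j}.
$$
Then $\int|P_f|^2d\nu_1=f^*(\mathrm{Id}+\lambda S)f$.

Let $Q_{i,n}$ be the fields associated with $U_n$. We claim that, for $i=0,1$ and $\deg P\le N$,
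$$
\sup_\Sigma|P|^2n^{-2Q_{i,n}}\le L^C\int|P|^2d\nu_i,\qquad\int e^{2(L-1)Q_{i,n}}\,d\nu_i\le L^C. \tag{6}
$$
By (3) and (4),
$$
\max_Iu^yn^{-U_n(u)}\le L^2\int u^y\,dH\qquad(y\le N). \tag{7}
$$
Combine this with $\xi^ye^{-L\xi}\le y!/L^y$ in the Poisson model, and with $a_y\le L^C$ in the NB model. We get $|\pi_y|^2\le L^Cn^{2Q_{0,n}}$, which gives the first bound for $i=0$. For $i=1$, use in addition that (3) implies
$$
|P(u)|n^{-U_n(u)}\le\sum_j|P(u_j)|n^{-U_n(u_j)}\qquad(u\in I).
$$

For the second bound, at $|z|^2=\xi u$ we have $2Q_{0,n}\le U_n(u)+\xi$ in the Poisson model, where $\mathbb Ee^{(L-1)\xi}=L$. In the NB model we have $2Q_{0,n}\le U_n(u)$. So (4) bounds the integral against $\nu_0$. Each added atom of $\nu_1$ contributes at most $e\lambda$.

*Step 2: Bergman measures.* Let $K_i(z)=\max_{\deg P\le N}|P(z)|^2/\int|P|^2d\nu_i$. We show that
$$
L^{-1}K_i\,\nu_i\to\sigma_i\quad\text{weakly}. \tag{8}
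$$
For a fixed measure and weight, such results are due to Bloom and Levenberg (2007) and Berman, Boucksom and Witt Nyström (2011). We adapt the large deviation argument of the former to varying measures.

The measure $K_i\nu_i$ is the intensity of $N+1$ random points with law $Z^{-1}|\Delta|^2\nu_i^{\otimes(N+1)}$, where $\Delta$ is the Vandermonde determinant. Applying (6) in each variable gives
$$
Z\ge e^{-o(L^2)}\sup|\Delta|^2n^{-2\sum_jQ_{i,n}(z_j)}\ge\exp\{-L^2(\mathcal E_i(\sigma_i)+o(1))\}.
$$
The last step averages the logarithm over independent points drawn from $\sigma_i/X$. It uses that $Q_{i,n}\to Q_i$ locally uniformly off $0$ and boundedly near $0$.

By the second bound in (6), for each $\delta>0$ the points satisfy
$$
-\log|\Delta|^2+2(L-1)\sum_jQ_{i,n}(z_j)\le L^2(\mathcal E_i(\sigma_i)+\delta)
$$
with probability tending to one. Consider any configurations that satisfy this with $\delta\to0$. Their measures $L^{-1}\sum\delta_{z_j}$ are tight, because $Q_{i,n}\ge|z|^2/(2\Theta)-1$. Truncating the energy kernel from above shows that every limit has finite logarithmic energy, and hence no atom at $0$. Lower semicontinuity then shows that its $\mathcal E_i$-value is at most $\mathcal E_i(\sigma_i)$. By uniqueness the limit is $\sigma_i$. Taking expectations gives (8).

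The measure $\sigma_0$ is rotation invariant and has no atom, so $\sigma_0(I)=0$. Since $K_1\le K_0$, every limit of $L^{-1}K_1\nu_0$ is at most $\sigma_0$ and gives no mass to $I$. Off $I$ it equals $\sigma_1$. Therefore
$$
L^{-1}(K_0-K_1)\nu_0\to\mu,\qquad 0\le\mu\le\sigma_0. \tag{9}
$$
The total mass on the left is $L^{-1}\operatorname{tr}D_\lambda$, which proves the first assertion.

*Step 3: identification of $A$.* Let $M$ be multiplication by $z-u(z)$ in $L^2(\nu_0)$, and let $\mathcal P$ be the projection onto polynomials of degree at most $N$. We have $\int|z|^4K_0\,d\nu_0=O(L)$, and $F$ is continuous off $0$. Hence (9) gives
$$
L^{-1}\|M^*\mathcal PD_\lambda^{1/2}\|_{HS}^2=L^{-1}\int F\,(K_0-K_1)\,d\nu_0\to\Gamma(U). \tag{10}
$$

Let $\tilde A$ be $A/s$ with a zero row appended. Since $w_{y+1}/w_y=b_y\bar t_y/s^2$, we have $\tilde A^T\pi_y=(z-\bar t_y/s)\pi_y$ for $y<N$.

Under the probability measure $|\pi_y|^2\nu_0$, the variables $u$ and $\xi$ are independent, with laws tilted by $u^y$ and $\xi^y$. The mean of $u$ is $\bar t_y/s$. For all but countably many $x\in(0,X)$, the function $x\log u-U(u)$ has a unique maximizer $u_x$. For such $x$ and $y=\lfloor xL\rfloor$, (4) and (7) show that $u\to u_x$ in probability.

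In the NB model $\xi\to1$, so $u(z)\to u_x$. In the Poisson model $\xi\to x$. Moreover $u(z)=u_x$ when $|z|^2=xu_x$, because both terms of
$$
U(u)+xu_x/u=\{U(u)-x\log u\}+x\{\log u+u_x/u\}
$$
are minimized at $u_x$. So again $u(z)\to u_x$ in probability.

Bounded convergence now gives $\|M\mathcal P-\tilde A^T\|_{HS}^2=o(L)$. Since $\|M\mathcal P\|_{HS}=\|M^*\mathcal P\|_{HS}$, we also have
$$
\|(\mathrm{Id}-\mathcal P)M^*\mathcal P\|_{HS}^2=\|(\mathrm{Id}-\mathcal P)M\mathcal P\|_{HS}^2=o(L).
$$
Thus $\|M^*\mathcal P-\tilde A\|^2_{HS}=o(L)$, and (10) proves the second assertion. ∎

### A.3 Proof of Proposition 2

Write $z=\rho e^{i\omega}$ with $0\le\omega\le2\pi$, so that $F=\rho^2(1-\rho)^2+4\rho^3\sin^2(\omega/2)$.

*Step 1: a test function.* For $\rho\le1$ let
$$
h(z)=\frac{32}\pi\sum_{j\ge1\text{ odd}}\frac{\rho^{j/2}\sin(j\omega/2)}{j(4-j^2)} .
$$
This function is harmonic in the unit disc slit along $[0,1]$. It vanishes on the slit and equals $4\sin^2(\omega/2)$ on the circle. Extend it by $2-2\operatorname{Re}(1/z)$ outside the disc.

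The distributional Laplacian of $h$ is $2\pi(\kappa+\kappa')$. Here $\kappa'$ is a signed measure with bounded density on the unit circle, and $\kappa$ is the measure on $[0,1]$ with
$$
\kappa[0,u]=\frac{32}{\pi^2}\sum_{j\text{ odd}}\frac{u^{j/2}}{j(4-j^2)} .
$$
By telescoping, $\sum_{j\text{ odd}}\frac1{j(4-j^2)}=\frac14$ and $\sum_{j\ge3\text{ odd}}\frac1{j^2-4}=\frac13$. Hence
$$
\kappa[0,1]=\frac8{\pi^2},\qquad\frac{d\kappa}{du}=\frac{16}{\pi^2u}\sum_{j\ge3\text{ odd}}\frac{u^{1/2}-u^{j/2}}{j^2-4}\ge\frac{1-u}2. \tag{11}
$$

Since $h$ is bounded, $\kappa+\kappa'$ has total mass zero, and $h$ is its logarithmic potential up to a constant. Fubini's theorem and $h=0$ on $I$ give
$$
\int h\,d\mu=\int\psi\,d(\kappa+\kappa'). \tag{12}
$$

The function $4\rho^3\sin^2(\omega/2)+(\rho^{1/2}-\rho^3)\sin(\omega/2)$ has the same boundary values as $h$ on the slit disc. Its Laplacian is
$$
\rho\{2+32\sin^2(\omega/2)-\tfrac{35}4\sin(\omega/2)\}\ge0,
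$$
so it is at most $h$. Since $\rho^{1/2}-\rho^3\ge\frac52\rho^3(1-\rho)$, it follows that
$$
F-h\le\rho^2(1-\rho)^2-\tfrac52\rho^3(1-\rho)\sin(\omega/2).
$$
Use $\sin(\omega/2)\ge\omega/\pi$ on $[0,\pi]$, and $\kappa(u,1]\ge(1-u)^2/4$ from (11). We obtain
$$
\frac1{2\pi}\int_0^{2\pi}(F-h)_+(\rho e^{i\omega})\,d\omega\le\frac{(1-\rho)^3}5\le\int_{\rho^2}^\rho\kappa(u,1]\,\frac{du}u. \tag{13}
$$

*Step 2: bounds on $\psi$ and $\mu$ in case (a).* If $U(0)\ge1$, then $Q_1=Q_0$ and $\Gamma(U)=0$. Assume therefore that $U(0)<1$. By convexity,
$$
U(u)=U(0)+\int_0^X\log_+\frac{u}{\beta(x)}\,dx
$$
for a nondecreasing $\beta$ with values in $(0,1]$. Use this formula to extend $U$ to $u>1$. By domination, $\phi_0=\frac12U(|z|^2)$. Thus $\sigma_0=\int_0^X\mathsf u_x\,dx$, where $\mathsf u_x$ is the uniform law on the circle $|z|^2=\beta(x)$.

Put $w(x)=U(0)+\int_0^x\log(1/\beta)$, and let $x_1$ be the largest $x\le X$ with $w(x)\le1$. Define
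$$
v_1=U(0)-\tfrac12+\int_0^{x_1}\log_+\frac{|z|}{\beta(x)}\,dx,\qquad v_2=\int_{x_1}^X\log_+\frac{|z|}{\sqrt{\beta(x)}}\,dx .
$$
Then $\phi_0-v_1-v_2\ge\frac12(1-w(x_1))\ge0$, and $v_1+v_2\le U-\frac12$ on $I$. Hence $v_1+v_2\le\phi_1$, which gives
$$
\psi(u)\le\frac12-\int_0^{x_1}\Big\{\log_+\frac u{\beta(x)}-\log_+\frac u{\sqrt{\beta(x)}}\Big\}\,dx. \tag{14}
$$

We also claim that
$$
\mu\le\int_0^{x_1}\mathsf u_x\,dx,\qquad\psi(\infty)\le C/\log X. \tag{15}
$$

Suppose first that $x_1<X$, so that $w(x_1)=1$. On $|z|^2\ge\beta(x_1-)$ we have $v_1+v_2=\phi_0$, and hence $\psi=0$. The function $\phi_1-v_2$ equals $v_1$ on this set, equals $\phi_1$ off it, and is at least $v_1$ everywhere. It is therefore subharmonic. Thus $\sigma_1\ge\int_{x_1}^X\mathsf u_x\,dx$, and (15) follows.

Suppose next that $x_1=X$. The first part of (15) is then contained in (9). Put $\delta=1/\log X$ and $x=X-\delta(\sqrt X+1)$, and consider the potential
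$$
\big\{x\log|z|+\tfrac12w(x)\big\}+\delta\log\big(|z|^{\sqrt X}|z-1|/2\big).
$$
The first term is at most $\phi_0$, and $\phi_0\le U$ on $I$. The second term is at most $0$ on the disc and at most $-\frac12$ on $I$. So the potential is at most $\phi_1$. Since $w$ is concave with values in $[0,1]$,
$$
\psi(\infty)\le\tfrac12\{w(X)-w(x)\}+\delta\log2\le C/\log X .
$$

*Step 3: proof of (a).* The mean of $\psi\ge0$ over the unit circle is $\psi(\infty)$, so $|\int\psi\,d\kappa'|\le C/\log X$. By (12), (14) and (15),
$$
\Gamma(U)\le\frac{\kappa[0,1]}2+\frac C{\log X}+\int_0^{x_1}\Big\{\int(F-h)_+\,d\mathsf u_x-\int_{\beta(x)}^{\sqrt{\beta(x)}}\kappa(u,1]\,\frac{du}u\Big\}\,dx .
$$
The integrand is nonpositive by (13), and $\kappa[0,1]/2=4/\pi^2$.

*Step 4: proof of (b).* Let $\rho=\sqrt\Theta$. Now $\phi_0=X\log_+(|z|/\rho)$, so $\mu$ is carried by the circle $|z|=\rho$. On that circle $F\ge\rho^3h(z/\rho)$. The potential $X\log(|z|/\rho)$ is at most $Q_1$ on $\Sigma$, so $\psi=0$ on the circle. Also $\psi\ge\frac12$ q.e. on $I$. The rescaled form of (12) gives
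$$
\Gamma(0)\ge\rho^3\int\psi(\rho u)\,d\kappa(u)\ge\tfrac12\rho^3\kappa[0,\rho].
$$
The right side tends to $4/\pi^2$ as $\rho\uparrow1$. ∎

### A.4 Proofs of Theorems 1A and 1B

By Lemma 1, we may work with estimators $\hat t$ based on $n$ observations. Jensen's inequality gives $p_y\le Be^{-\epsilon t_y}$ in every model.

In the Poisson model, $e^{(1-\eta)\theta}p(y\mid\theta)=\eta^{-y}p(y\mid\eta\theta)\le\eta^{-y}$. So for every $\eta\in(0,1+\epsilon)$, Jensen's inequality also gives
$$
p_y\le B\eta^{-y}e^{-(1+\epsilon-\eta)t_y}. \tag{16}
$$
In this model we take $X=X_\epsilon$. The choice $\eta=1+\epsilon/2$ then yields
$$
\sum_{y\ge N}p_y(1+t_y^2)=O(n^{-2}). \tag{17}
$$

**Scaled loss, Poisson and Binomial upper bounds.** Use Definition 2. In the Binomial model $t_0\le\mathbb E\theta\le T_0$. In either model, if $t_y>T_y$, then the bounds on $p_y$ give $np_y(\hat t_y-t_y)^2\le np_yt_y^2\le BT_y^2/L$ for large $n$. Together with (2), this shows that in all cases
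$$
np_yb_y^{-1}\,\mathbb E(\hat t_y-t_y)^2\le\big(\sqrt{T_y}+T_y/\sqrt{b_y}\big)^2 .
$$
Summing over $y<m$ gives the Binomial bound. The Poisson bound follows from (17) and
$$
\sum_{y<N}\frac{T_y^2}{y+1}\sim\frac{L^2\log L}{(1+\epsilon)^2},\qquad\sum_{y<N}T_y=O(L^2\log\log L).
$$

**Scaled loss, Binomial lower bound.** Fix $\Theta<1/\epsilon$. Apply Lemma A with $\theta_j=\Theta L+j$ and $\gamma_j=L^{-2}n^{-\epsilon\Theta}$. Inverting the Vandermonde matrix gives $\|V^{-1}\|\le n^{\epsilon\Theta}L^C$. Since $q_y\le n^{-\epsilon\Theta}$, we get $S\ge n^{1-\epsilon\Theta}L^{-C}\mathrm{Id}$, so $D_\lambda\to\mathrm{Id}$. Also $\bar t_y\ge\Theta L$. Hence
$$
n\mathcal R_{n+1}^{(1)}\ge(1-o(1))\,\Theta^2L^2\sum_{y=1}^{m-1}b_y^{-1}.
$$
Now let $\Theta\uparrow1/\epsilon$.

**Scaled loss, Poisson lower bound.** For a profile $U_n=U$, make the choice
$$
\theta_j=su_j,\qquad\gamma_j=L^{-2}n^{-U(u_j)}g(su_j). \tag{18}
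$$
It satisfies the hypotheses of Lemma A, by $U\ge U_*$ and (17). It produces the matrices of Section 3.1 with $H=H_0$.

Take $\Theta<1/(1+\epsilon)$ and the constant profile $U\equiv\alpha:=(1+\epsilon)\Theta<1$. Suppose that $f^*(\mathrm{Id}+\lambda S)f\le1$. By (6),
$$
|P_f(z)|\le n^{\alpha/2+|z|^2/(2\Theta)+o(1)}\ \text{ on }\mathbb C,\qquad|P_f|\le n^{\alpha-1/2+o(1)}\ \text{ on }I .
$$
Consider the disc $|z|<2\rho$ slit along $[0,2\rho]\subset I$. Seen from $|z|\le\rho$, the slit has harmonic measure at least an absolute constant $c_0>0$. By the two-constants theorem,
$$
L^{-1}\log|P_f(z)|\le\frac\alpha2+\frac{2\rho^2}\Theta-\frac{c_0(1-\alpha)}2+o(1)\le\frac\alpha2-2\delta\qquad(|z|\le\rho)
$$
for suitably small fixed $\rho,\delta>0$.

For $y\le\min(L,N)$ we have $w_y\le n^{-\alpha}$. Cauchy's estimate therefore gives $|f_y|\le\rho^{-y}n^{-2\delta}\le n^{-\delta}$ for $y\le cL$. Taking the supremum over $f$ shows that $(\mathrm{Id}-D_\lambda)_{yy}\le n^{-2\delta}$ for these $y$.

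By log-convexity of moments and (7),
$$
\frac{\bar t_y}L\ge\Big(\frac{\int u^ydH_0}{\int dH_0}\Big)^{1/y}\ge\Theta(N+1)^{-1/y}.
$$
Lemma A now gives
$$
n\mathcal R_{n+1}^{(k)}\ge(1-o(1))\,\Theta^2L^2\sum_{\log^2L\le y\le cL-1}(y+1)^{-k}. \tag{19}
$$
For $k=1$ the sum is asymptotic to $\log L$. Let $\Theta\uparrow1/(1+\epsilon)$.

**Regular loss, Poisson model.** Take $\Theta=3/\epsilon$. For every profile, Lemma A with (18) and Proposition 1 give $n\mathcal R_{n+1}^{(0)}\ge(\Gamma(U)-o(1))L^3$.

For the upper bound, use Lemma B for $y<N$ and set $\hat t_y=0$ for $y\ge N$. By (17), this has regret at most $(\Gamma_\epsilon+o(1))L^3/n$ for priors in $\mathcal G$ supported on $[0,\Theta L]$.

A general $G\in\mathcal G$ gives mass at most $Bn^{-3}$ to $(\Theta L,\infty)$, and its conditional law $G'$ on $[0,\Theta L]$ lies in $\mathcal G$. Since $\hat t=O(L)$, the risk under $G$ exceeds the risk under $G'$ by at most $O(L^2n^{-2})$. The Bayes risk of $G$ is at least $1-Bn^{-3}$ times that of $G'$. So the upper bound extends to all of $\mathcal G$.

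Finally, $\Gamma_\epsilon<\infty$ because $\operatorname{tr}AA^T\le CL^3$ uniformly over profiles. The upper bound and (19) with $k=0$ show that $\Gamma_\epsilon>0$.

**NB model.** Lemmas B and C and Proposition 2(a) give, over all priors,
$$
\limsup_n\frac{n\mathcal R_n^{(0)}}L\le\frac4{\pi^2}+\frac C{\log X}+\frac{C_r}X .
$$
Let $X\to\infty$. For $k=1$, replace $\hat t_y$ for $y<\sqrt L$ by $\mathsf{Rob}_y(\hat p,1)$, with $\hat p$ the empirical pmf. By (2), these cells cost $O(\sqrt L/n)$. On the other cells $b_y^{-1}=1+o(1)$, so the same bound holds.

For the lower bound, take $U=0$, $\Theta<1$ and $X=3/\log(1/\Theta)$. The choice (18) satisfies the hypotheses of Lemma A, because $\sum\gamma_j=O(1/L)$ and $\sum_{y>N}a_y\Theta^y=n^{-3+o(1)}$. Since $b_y^{-k}\ge1$, Propositions 1 and 2(b) give the matching bound for both losses, already over $\mathcal G$.

**Regular loss, Binomial model.** Take a prior with small positive masses at $m+2$ distinct positive points $\theta_j$, and the remaining mass at $0$. Choose $\mathbf c\ne0$ with $\sum_jc_j\theta_j^y/g(\theta_j)=0$ for all $y\le m$. Then $\sum c_j=0$. By the Vandermonde determinant, the corresponding sum for $y=m+1$ is nonzero. Adding a small multiple of $\mathbf c$ to the masses therefore gives a second prior in $\mathcal G$ with the same marginal and a different value $t_m'$. Hence $\mathcal R_n^{(0)}\ge p_m(t_m-t_m')^2/4$ for all $n$. ∎

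### A.5 Proofs of Lemmas A, B and C

**Proof of Lemma A.** We use the van Trees inequality (Gill and Levit, 1995). Consider a smooth model with Fisher information matrix $\mathcal I(\mathbf c)$, and a prior density on a box that vanishes on the boundary and has information matrix $\mathcal J$. Then every estimator of a smooth scalar $t(\mathbf c)$ satisfies
$$
\mathbb E(\hat t-t)^2\ge(\mathbb E\nabla t)^T(\mathbb E\mathcal I+\mathcal J)^{-1}\,\mathbb E\nabla t .
$$

Let $G_{\mathbf c}$ give mass $(1+c_j)\gamma_j$ to $\theta_j$ and the remaining mass to $0$. Let the $c_j$ be independent with density $L\cos^2(\pi Lc/2)$ on $[-1/L,1/L]$, so that $\mathcal J=\pi^2L^2\,\mathrm{Id}$. For large $n$ we have $G_{\mathbf c}\in\mathcal G$ and $p_0=1-o(1)$. For $y\ge1$ we have $p_y=(1+O(1/L))q_y$.

The cells $1\le y\le N$ contribute at most $(1+o(1))L^{-4}W^TW$ to $\mathcal I$. The cells $y>N$ contribute at most $2\,\mathrm{Id}$. By Cauchy–Schwarz, the cell $0$ contributes at most $(1-p_0)/p_0$ times the total of the others. Thus
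$$
\mathbb E\mathcal I+\mathcal J\le(1+o(1))L^{-4}(W^TW+L^7\,\mathrm{Id}).
$$

For $1\le y<N$, differentiating $t_y=b_yp_{y+1}/p_y$ shows that $\mathbb E\nabla t_y$ is row $y$ of $L^{-2}(nq_y)^{-1/2}A'W$. Here each entry of $A'$ is $1+O(1/L)$ times that of $A$. Since $W(W^TW+\lambda^{-1}\mathrm{Id})^{-1}W^T=D_\lambda$, we obtain
$$
nq_y\,\mathbb E(\hat t_y-t_y)^2\ge(1-o(1))(A'D_\lambda A'^T)_{yy}.
$$
Replacing $A'$ by $A$ changes this entry by at most $CL^{-1}(AA^T)_{yy}$. Sum over $y$ and apply Lemma 1. ∎

**Proof of Lemma B.** Put $\eta=1/\log L$, $\tau_0=L^{1/4}/n$ and $\tau=L^{1/3}/n$. Let $\tilde p$ be the empirical pmf of the first $\lceil\eta n\rceil$ observations, and $\check p$ that of the rest.

*Step 1: the pilot estimate.* Let $\mathcal B$ be the event that $|\tilde p_y-p_y|\le\eta(p_y+\tau_0)$ for all $y\le N$. Bernstein's inequality gives $\mathbb P(\mathcal B^c)=o(L^{-7})$. Choose a prior $G'$ in the class whose marginal $p'$ satisfies the same inequalities. If there is none, use the preliminary estimate $\hat t=0$ and go to Step 5. Until that step we condition on a pilot sample in $\mathcal B$.

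Define the profile
$$
U_n(u)=\max\Big\{U_*(u),\ \max_{y\le N}\frac1L\log\frac{a_y(su)^y}{p_y'+\tau_0}\Big\}.
$$
Let $H_G$ be the image of $dG/g$ under $\theta\mapsto\theta/s$, so that $p=\int\mathbf v\,dH_G$ on $\{0,\dots,N\}$. Then
$$
\int n^{U_n}dH_G\le\int n^{U_*}dH_G+\sum_{y\le N}\frac{p_y}{p'_y+\tau_0}=O(L), \tag{20}
$$
and the same holds for $G'$. So $H=H_{G'}+H_0$ satisfies (4). Every column of $V$ is at most $p'+\tau_0$ entrywise, and therefore
$$
q_y+\tau_0=(1+o(1))(p_y+\tau_0)\qquad(y\le N). \tag{21}
$$

The profiles $U_n$ and their slopes are uniformly bounded, and in the NB model the slopes are at most $X$. Thus every sequence of priors and pilot samples has a subsequence to which Proposition 1 applies. It suffices to prove the bound along such a subsequence.

*Step 2: the subspace.* Let $\Pi$ be the spectral projection of $S$ for $[L^{-4},\infty)$, and let $\lambda=L^{-7}$. Then
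$$
D_\lambda-L^{-4}\,\mathrm{Id}\le\Pi\le D_{L^5}+L^{-1}\,\mathrm{Id}.
$$
By the first assertion of Proposition 1, $\Pi-D_\lambda$ has trace norm $o(L)$.

Let $\mathcal Y=\{y\le N:q_y\ge\tau\}$, let $\chi$ be the coordinate projection onto $\mathcal Y$, and let $\Pi'$ be the orthogonal projection onto the range of $\chi\Pi$. For $y\notin\mathcal Y$, (4) gives $(D_\lambda)_{yy}\le\lambda S_{yy}\le\lambda L^4nq_y\le L^{-2}$. Hence $\|(\mathrm{Id}-\chi)\Pi\|_{HS}^2=o(L)$. Since $\operatorname{rank}\Pi'\le\operatorname{rank}\Pi$,
$$
\|\Pi-\Pi'\|_{HS}^2\le2\|(\mathrm{Id}-\Pi')\Pi\|_{HS}^2\le2\|(\mathrm{Id}-\chi)\Pi\|_{HS}^2=o(L).
$$
The second assertion of Proposition 1 now yields
$$
\|A\Pi'\|_{HS}^2\le(\Gamma^*+o(1))s^2L. \tag{22}
$$

*Step 3: cells with $y,y+1\in\mathcal Y$.* Set
$$
\hat p=\operatorname{diag}(q)^{1/2}\,\Pi'\operatorname{diag}(q)^{-1/2}\check p,\qquad\hat t_y=\mathsf{Rob}_y(\hat p,s\Theta).
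$$
Let $e=\hat p-p$ and $\zeta=\sqrt n\,\chi\operatorname{diag}(q)^{-1/2}e$. By (3) and (20), $p=V\mathbf c$ with $\|\mathbf c\|_2=O(L^{3/2})$. Therefore
$$
\|\mathbb E\zeta\|\le\|(\mathrm{Id}-\Pi)W\mathbf c\|\le L^{-2}\|\mathbf c\|=o(1).
$$
By (21), $\operatorname{Cov}\zeta\le(1+o(1))\Pi'$. Each $\zeta_y-\mathbb E\zeta_y$ is a sum of independent terms bounded by $C/\sqrt{n\tau}$, so $\mathbb E\zeta_y^4=O(1)$.

The event $|e_y|>\eta p_y$ thus contributes at most $Cs^2/(\eta^4np_y)=o(s^2)$ to $np_y\mathbb E(\hat t_y-t_y)^2$. On its complement, (1) and (21) give
$$
\sqrt{np_y}\,|\hat t_y-t_y|\le|(A\zeta)_y|+o(s)(|\zeta_y|+|\zeta_{y+1}|).
$$
By (22), these cells contribute at most $(\Gamma^*+o(1))s^2L/n$ in total.

*Step 4: the other cells $y<N$.* Set $\hat t_y=b_y$ if $q_y<4\tau$, and $\hat t_y=0$ otherwise. For all $y<N$ define
$$
c_y=\min(t_y/b_y,2)-1,\qquad\Psi_y=c_y(\Phi_{y+1}-\Phi_y)\ge0,\qquad\text{where }\Phi_y=\min(p_y,10\tau).
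$$

In the first case $p_y\le5\tau$. Then $\Psi_y\ge p_yc_y^2$ and $(b_y-t_y)^2\le Cs^2c_y^2$. In the second case $p_y\ge3\tau$ and $p_{y+1}\le2\tau$. Then $\Psi_y\ge\tau/3$ and $p_yt_y^2=b_yt_yp_{y+1}\le Cs^2\tau$. In both cases the cell costs at most $Cs^2\Psi_y$.

Since $t_y$ and $b_y$ are nondecreasing, $c_{y-1}-c_y\le2\log(b_y/b_{y-1})$. Summation by parts gives $\sum_{y<N}\Psi_y=O(\tau\log L)$. So these cells contribute $o(s^2L/n)$.

*Step 5: protection against a bad pilot.* Let $J_y$ be the interval with center $\mathsf{Rob}_y(\check p,s\Theta)$ and half-width $sL^2/\sqrt{1+n\check p_y}$. The final estimate is the point of $J_y$ nearest to $\hat t_y$. It lies in $[0,Cs]$.

With probability at least $1-e^{-cL^2}$, we have $|\check p_y-p_y|\le L\sqrt{p_y/n}+L^2/n$ for all $y\le N$. On this event,
$$
t_y\in J_y,\qquad p_y|J_y|^2\le Cs^2L^6/n .
$$
For $np_y\ge16L^2$ this follows from (1) and $\check p_y\asymp p_y$. For $np_y<16L^2$ it holds because the half-width lies between $s\Theta$ and $sL^2$.

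On that event, the last adjustment does not increase the error, and $\mathcal B^c$ contributes $o(s^2/n)$. The complementary event is negligible. ∎

**Proof of Lemma C.** All sequences below are indexed by $y\ge N$, and constants depend only on $r$.

*Step 1: the subspace.* Cover $\{\theta:n^{-5}\le1-\theta\le3/X\}$ by the intervals $v\le1-\theta\le6v/5$, where $v=(3/X)(5/6)^i$ and $1\le i\le CL$. Choose $\lceil6L\rceil$ points in each interval, all distinct, and call them $\theta_j$. Then
$$
\sum_j(1-\theta_j)\le CL/X. \tag{23}
$$
Let $E$ be the span of the sequences $p(\cdot\mid\theta_j)$.

The map $\theta\mapsto p(\cdot\mid\theta)\in\ell^1$ is analytic and bounded by $3^r$ on $|\theta-(1-v)|\le v/2$. By Hermite's remainder formula, its interpolation error on the corresponding interval is at most $C(2/3)^{6L}$. For $1-\theta>3/X$ the sequence has norm at most $n^{-3+o(1)}$. For $1-\theta<n^{-5}$ its squared $\ell^2$ norm is at most $\max_yp(y\mid\theta)\le1-\theta$, because the NB law is a convolution with a geometric law. So for large $n$, every marginal $p$ lies within $\ell^2$ distance $n^{-2}$ of $E$.

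*Step 2: the estimator.* Split the sample into halves with empirical pmfs $\tilde p$ and $\check p$. Put $\tau=C_1L/n$, with $C_1$ large, and $q=\tilde p+\tau$. With probability $1-O(n^{-2})$,
$$
\tfrac12\le q_y/(p_y+\tau)\le2\quad\text{for all }y .
$$
For the at most $n$ cells with $p_y\ge1/n$, this follows from Bernstein's inequality. For the other cells, a count of at least $j\ge1$ has probability at most $np_y/j!$, and we sum over $y$. We condition on a pilot sample in this event.

Let $\hat p$ be the projection of $\check p$ onto $E$ in $\ell^2(1/q)$. Set $\hat t_y=\mathsf{Rob}_y(\hat p,1)$ if $q_y\ge4\tau$, and $\hat t_y=1$ otherwise. Write $e=\hat p-p$ and $d_y=1-t_y$.

*Step 3: cells with $q_y\ge4\tau$.* Here $p_y\ge\tau$. The bias of $e/\sqrt q$ has squared norm at most $n^{-3}$. Each centered coordinate is an average of independent terms that are bounded by $2/\sqrt\tau$ and have variance at most $2$. Hence $\mathbb P(|e_y|>p_y/2)\le2e^{-cn\tau}\le n^{-2}$, and these events are negligible.

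Put $\zeta_y=e_y/\sqrt{p_y+\tau}$ for all $y\ge N$. Define the weighted shift $(Z\zeta)_y=z_y\zeta_{y+1}$, where $z_y\ge0$ and
$$
z_y^2=\frac{b_y^2(p_{y+1}+\tau)}{p_y+\tau}\le1-\frac{d_yp_y}{p_y+\tau}.
$$
The inequality uses $b_y\le1$. On the present cells, if $|e_y|\le p_y/2$, then (1) gives
$$
p_y(\hat t_y-t_y)^2\le8\{t_y(Z\zeta-\zeta)_y+d_yz_y\zeta_{y+1}\}^2\le32\{(Z\zeta-\zeta)_y^2+(1-z_y^2)\zeta_{y+1}^2\}.
$$
The sum of the right side over $y$ is at most $64\langle\zeta,(\mathrm{Id}-Z)\zeta\rangle$, a nonnegative quadratic form.

Let $\Pi$ be the orthogonal projection onto $E/\sqrt{p+\tau}$. The vector $\zeta-\mathbb E\zeta$ lies in this space and has covariance at most $(C/n)\,\mathrm{Id}$. Its covariance is therefore at most $(C/n)\Pi$.

The space has the basis $(a_y\theta_j^y/\sqrt{p_y+\tau})_y$, which consists of eigenvectors of $Z$ with eigenvalues $\theta_j$. By (23), the expected cost of these cells is at most
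$$
\frac Cn\operatorname{tr}\{(\mathrm{Id}-Z)\Pi\}+O(n^{-2})=\frac Cn\sum_j(1-\theta_j)+O(n^{-2})\le\frac{CL}{nX}.
$$

*Step 4: cells with $q_y<4\tau$.* Here $p_y\le7\tau$, and the cell costs $p_yd_y^2$. Let $\bar d_y=(2/X)\sqrt{N/y}$. Since $p_y\le a_yt_y^y$, the cells with $d_y>\bar d_y$ have total probability at most $n^{-2+o(1)}$.

Let $\Phi_y=\min(p_y,7\tau)$. Since $p_{y+1}\le t_yp_y+rp_y/y$, the quantity $(1+r/y)\Phi_y-\Phi_{y+1}$ is nonnegative for all $y$. On the present cells it is at least $p_yd_y$. As $\bar d_y$ is decreasing, the remaining cost is at most
$$
\sum_{y\ge N}\bar d_y\Big\{\Big(1+\frac ry\Big)\Phi_y-\Phi_{y+1}\Big\}\le7\tau\Big(\bar d_N+r\sum_{y\ge N}\frac{\bar d_y}y\Big)\le\frac{CL}{nX}.
$$
This completes the proof. ∎
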